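\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem*{rem}{Remark}
\newcommand{\G}{\Gamma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Sy}{\mathfrak{S}}
\newcommand{\Sal}{\mathrm{Sal}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\eps}{\varepsilon}

\title{Mod $2$ Homology of Artin Groups in All Degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We express the mod $2$ homology of every Artin group, in every degree, through normalizers of finite parabolic subgroups of its Coxeter group. Centralizers of involutions likewise give the rational homology in every degree and the integral homology up to degree $3$. The proofs rest on (A) fixed point sets in the Davis complex and (B) Eng's theorem on Poincar\'e polynomials at $-1$. The recent solution of the $K(\pi,1)$ conjecture is used only to pass from the orbit space to the group.
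\end{abstract}

\maketitle

\section{Introduction}

A Coxeter graph $\G$ prescribes a finite set of generators and a braid relation for some pairs of them. The group so presented is the Artin group $A(\G)$. This class contains the braid groups and ranges from free groups to free abelian groups. Making the generators involutions gives a projection $p:A(\G)\to W(\G)$ onto the Coxeter group.

The two groups are also linked by geometry. The group $W(\G)$ acts freely on the complement of its complexified reflection arrangement, and $A(\G)$ is the fundamental group of the orbit space $N(\G)$. The asphericity of $N(\G)$, long known as the $K(\pi,1)$ conjecture, is proved for all $\G$ in a recent preprint of OpenAI \cite{OpenAI}.

Formulas for the homology that hold for all $\G$ have so far been limited to low degrees. Clancy and Ellis \cite{CE} showed that $H_2(N(\G);\Z)\cong\Z_2^{p(\G)}\oplus\Z^{q(\G)}$ for certain graph invariants $p(\G)$ and $q(\G)$. Akita and Liu \cite{AL} proved $H_2(A(\G);\Z_2)\cong\Z_2^{p(\G)+q(\G)}$, and \cite{OpenAI} now identifies $H_2(A(\G);\Z)$ with the group of Clancy and Ellis. In higher degrees, \cite{OpenAI} shows that Salvetti's chain complex computes the homology of $A(\G)$. The homology of that complex has been worked out family by family: see \cite{Fuks} for braid groups, \cite{Sal} for the exceptional finite types, \cite{Wei} for the classical finite and affine types other than $\widetilde A_n$, and \cite{ELM} for even Artin groups. For Coxeter groups, Boyd \cite{Boyd} has a general formula in degree $3$. We know of no earlier counterpart for Artin groups in any degree above $2$.

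We give formulas for all graphs and all degrees. Write $W=W(\G)$. A finite parabolic subgroup $P$ of $W$ is \emph{$2$-cuspidal} if none of its proper parabolic subgroups has odd index in it. For such $P$, put
\[
\pi_P=N_W(P)\big/\langle\text{elements of finite order in }N_W(P)\rangle .
\]
The principal theorem reads as follows.

\begin{thm}\label{A}
For every Coxeter graph $\G$ and every $k\geq0$,
\[
H_k(A(\G);\Z_2)\cong\bigoplus_{P}H_{k-\rk P}(\pi_P;\Z_2),
\]
where $P$ runs over the conjugacy classes of $2$-cuspidal parabolic subgroups of $W$. Moreover, $p_*:H_k(A(\G);\Z_2)\to H_k(W;\Z_2)$ is injective.
\end{thm}

Each $\pi_P$ has an explicit finite classifying space (Proposition \ref{YP}). The case $k=2$ is the theorem of Akita and Liu, and the case $k=3$ can also be read off from the graph (Corollary \ref{low}). If $W$ is finite, the $k$-th mod $2$ Betti number simply counts the classes of rank $k$. For braid groups, this count and the injectivity of $p_*$ are due to Fuks \cite{Fuks}.

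Integral homology is governed by involutions, among which we include $1$. Let $V_w$ be the $(-1)$-eigenspace of an involution $w$ in the geometric representation, and put
\[
\rk w=\dim V_w,\qquad G_w=C_W(w)\big/\langle\text{reflections of $W$ commuting with }w\rangle .
\]
In Subsection \ref{inv} we define a sign character $\eps_w$ of $G_w$. Let $d(\G)$ be the largest $d$ such that $\G$ has a full subgraph of type $A_{2d-1}$.

\begin{thm}\label{B}
For every Coxeter graph $\G$ and every $k\geq 0$ there is a split epimorphism
\[
\bigoplus_{w}H_{k-\rk w}(G_w;\Z^{\eps_w})\longrightarrow H_k(A(\G);\Z),
\]
where $w$ runs over the conjugacy classes of involutions of $W$. It is an isomorphism for $k\leq3$, and it becomes an isomorphism for all $k$ after inverting $d(\G)!$.
\end{thm}

In particular, this describes the rational homology and the third integral homology of all Artin groups, and the entire integral homology when $\G$ has no full subgraph of type $A_3$. The map need not be injective for $k=4$ (Example \ref{sharp}). For finite $W$, the link between rational cohomology and classes of involutions was found by Felder and Veselov \cite{FV}.

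Several ideas in the proofs have earlier sources. Splitting a parabolic normalizer into a reflection group and a chamber stabilizer goes back to Howlett \cite{How}, Brink \cite{Brink} and Borcherds \cite{Bor}. For finite $W$, parabolic closures of Sylow subgroups are studied in \cite{Tow}, and the groups $G_w$ in \cite{Serre}. Sorting Salvetti's cells by a valuation is a method familiar from local coefficients \cite{PS}, and our counting modulo $2$ is that of Smith theory.

\section{Preliminaries}

This section fixes notation and states the known results that we need. General references are \cite{Davis,Hum} for Coxeter groups and \cite{Paris} for Artin groups.

\subsection{Coxeter groups}
Let $\G$ be a Coxeter graph with labels $m(s,t)$ on a finite, non-empty, totally ordered vertex set $S$. Let $\ell$ be the length function of $(W,S)$. A subset $T\subset S$ is \emph{spherical} if $W_T=\langle T\rangle$ is finite, and then $w_T$ denotes the longest element of $W_T$. For $s\in T$ we write $T-s$ for $T\setminus\{s\}$, we let $D(T,s)$ be the set of shortest representatives of the cosets in $W_T/W_{T-s}$, and we put $[T:s]=(-1)^{\#\{t\in T\mid t<s\}}$.

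Let $V$ be the geometric representation and $s_\alpha$ the reflection in a root $\alpha\in V$. A \emph{parabolic subgroup} $Q$ is any conjugate of some $W_T$. We write $\Phi(Q)$ for the set of roots $\alpha$ with $s_\alpha\in Q$, and $V(Q)$ for their span, and put $\rk Q=\dim V(Q)$. The following facts are standard; see Chapters 4--8 and Appendix D of \cite{Davis}.

\begin{itemize}
\item[(C1)] Every finite subgroup lies in a finite parabolic subgroup, and intersections of parabolic subgroups are parabolic. So a finite subgroup lies in a smallest parabolic subgroup, its \emph{parabolic closure}. The parabolic subgroups of $W$ contained in $W_T$ are those of $(W_T,T)$.

\item[(C2)] The \emph{Davis complex} $X$ is a contractible $W$-complex with a cell $\sigma$, of \emph{type} $T$, for each coset $gW_T$ with $T$ spherical. The face relation $\tau\leq\sigma$ is inclusion of cosets. The stabilizer of $\sigma$ is $W_\sigma=gW_Tg^{-1}$, so $W_\tau\subset W_\sigma$ if $\tau\leq\sigma$. The cell $\sigma$ is modeled on the convex hull of a free $W_\sigma$-orbit in the Euclidean space $V(W_\sigma)$. In these models, $W$ acts through $V$ and faces are attached by translations. The cells $\sigma_T$ given by the cosets $W_T$ can be oriented so that
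\begin{equation}\label{bd}
\partial\sigma_T=\sum_{s\in T}[T:s]\sum_{\beta\in D(T,s)}(-1)^{\ell(\beta)}\beta\sigma_{T-s}.
\end{equation}

\item[(C3)] The interior $U\subset V^*$ of the Tits cone is convex, and $W$ acts properly on it. The reflection hyperplanes cut $U$ into strata $F_\sigma$, equivariantly indexed by the cells of $X$. Every point of $F_\sigma$ has stabilizer $W_\sigma$, and the star $\bigcup_{\tau\leq\sigma}F_\tau$ is open and convex.
\end{itemize}

\begin{thm}[\cite{Ric}]\label{Ric}
Every involution of $W$ is conjugate to $w_J$ for some spherical $J$ such that $w_J$ acts as $-1$ on $V(W_J)$.
\end{thm}

\subsection{Artin groups}
The group $A(\G)$ has generators $a_s$ $(s\in S)$. For $s\neq t$ with $m(s,t)<\infty$ it has the relation $a_sa_ta_s\cdots=a_ta_sa_t\cdots$, with $m(s,t)$ letters on each side. Let $M(\G)$ be the complement of the complexified reflection hyperplanes in $U+\sqrt{-1}\,V^*$, and let $N(\G)=M(\G)/W$. By van der Lek's theorem, $\pi_1(N(\G))\cong A(\G)$, and the covering $M(\G)\to N(\G)$ has monodromy $p$ (see \cite{Paris}). We denote the classifying map by $c:N(\G)\to K(A(\G),1)$.

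\subsection{$K(\pi,1)$ conjecture}

\begin{thm}[{\cite[Theorem 1.1]{OpenAI}}]\label{Kpi1}
For every Coxeter graph $\G$ with finitely many vertices, the Salvetti complex, and hence $N(\G)$, is aspherical. Thus $c$ is a homotopy equivalence.
\end{thm}

Our examples need only the classical cases of finite type \cite{Del} and of type $\widetilde A_n$ \cite{Oko}.

\subsection{Homology of $N(\G)$}\label{HN}

\begin{thm}[\cite{Sal,DS}; see also \cite{Paris}]\label{Sal}
The space $M(\G)$ is equivariantly homotopy equivalent to a free $W$-complex whose cellular chain complex $\Sal_*$ has a $\Z W$-basis $\{e_T\mid T\text{ spherical}\}$, with $\deg e_T=\#T$ and
\[
\partial e_T=\sum_{s\in T}[T:s]\sum_{\beta\in D(T,s)}(-1)^{\ell(\beta)}\beta e_{T-s}.
\]
In particular, $\Sal_*\otimes_W\Z$ and $\Sal_*\otimes_W\Z_2$ compute the integral and the mod $2$ homology of $N(\G)$.
\end{thm}

Two small complexes appear in low degrees. The graph $\G_{odd}$ consists of all vertices and the odd-labeled edges of $\G$. The square complex $\G_{sq}$ has a vertex for each subset of $S$ of type $A_1\times A_1$, an edge for each subset of type $A_1\times I_2(m)$, and a square for each subset of type $I_2(m)\times I_2(m')$. Here $m,m'\geq3$ are odd, and incidence is inclusion; compare \cite{Boyd}. The invariants of Clancy and Ellis satisfy
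\begin{equation}\label{pq}
p(\G)+q(\G)=b_0(\G_{sq})+\#\{\{s,t\}\mid m(s,t)\geq4\text{ is even}\}+b_1(\G_{odd}).
\end{equation}

\section{Homology of Artin groups in all degrees}

By Theorem \ref{Kpi1}, the two theorems of the introduction follow from the next statement. Its proof does not use Theorem \ref{Kpi1}.

\begin{thm}\label{main}
Let $\G$ be any Coxeter graph and $k\geq0$.
\begin{enumerate}
\item $H_k(N(\G);\Z_2)\cong\bigoplus_PH_{k-\rk P}(\pi_P;\Z_2)$.
\item $p_*c_*:H_k(N(\G);\Z_2)\to H_k(W;\Z_2)$ is injective.
\item There is a split epimorphism $\bigoplus_wH_{k-\rk w}(G_w;\Z^{\eps_w})\to H_k(N(\G);\Z)$. It is bijective for $k\leq3$, and for all $k$ after tensoring with $\Z[1/d(\G)!]$.
\end{enumerate}
\end{thm}

Here is the plan. The boundary coefficients of $\Sal_*\otimes_W\Z$ count facets of cells of $X$ that are stable under an involution (Subsection \ref{SEng}). Modulo $2$, they also count facets stable under a Sylow $2$-subgroup. This suggests comparing $\Sal_*$ with fixed point sets in $X$. In Subsection \ref{fix} we cut such sets into contractible pieces. We apply the construction to $2$-cuspidal subgroups in Subsection \ref{cusp} and to involutions in Subsection \ref{inv}. In both cases the pieces account for the whole Salvetti complex. Subsection \ref{proof} passes from them to group homology.

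\subsection{Eng's theorem}\label{SEng}

\begin{thm}[\cite{Eng}]\label{Eng}
Let $T$ be spherical and $s\in T$. Then $\sum_{\beta\in D(T,s)}(-1)^{\ell(\beta)}$ is the number of cosets in $W_T/W_{T-s}$ fixed under left multiplication by $w_T$.
\end{thm}

We denote this number by $f(T,s)$. The differential of $\Sal_*\otimes_W\Z$ is therefore
\begin{equation}\label{triv}
\partial e_T=\sum_{s\in T}[T:s]\,f(T,s)\,e_{T-s}.
\end{equation}

\subsection{Fixed point complexes}\label{fix}
Let $P$ be a finite parabolic subgroup and $\overline N=N_W(P)/P$. An open cell of $X$ meets $X^P$ exactly when $P$ stabilizes it. By (C2), $X^P$ is thus a complex of convex polytopes $\sigma^P$, one for each $\sigma$ with $P\subset W_\sigma$. We have $\dim\sigma^P=\dim\sigma-\rk P$, and the faces of $\sigma^P$ are the $\tau^P$ with $\tau\leq\sigma$ and $P\subset W_\tau$. The group $\overline N$ acts on $X^P$, and the stabilizer of $\sigma^P$ is $N_{W_\sigma}(P)/P$.

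Let $\cR\subset\overline N$ be a conjugation-invariant set of elements acting as linear reflections on $(V^*)^P$. Let $X(\cR)$ be the union of the cells $\sigma^P$ whose stabilizer is disjoint from $\cR$. Stabilizers decrease on passing to faces, so $X(\cR)$ is an $\overline N$-invariant subcomplex.

\begin{prop}\label{chamber}
The components of $X(\cR)$ are contractible, and $\langle\cR\rangle$ permutes them simply transitively. Consequently, the stabilizer in $\overline N$ of a component maps isomorphically onto $\overline N/\langle\cR\rangle$.
\end{prop}

\begin{proof}
The set $L=U^P$ is open and convex in $(V^*)^P$, and $\overline N$ acts properly on it. The action is faithful because some point of $L$ has stabilizer exactly $P$. Each $r\in\cR$ fixes the midpoint of $x$ and $rx$, so its \emph{mirror} $L^r$ is a non-empty hyperplane section of $L$. The mirrors are locally finite by properness. Distinct elements of $\cR$ have distinct mirrors, since a product of two reflections with the same mirror is unipotent and lies in a finite stabilizer.

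Let $L'$ be the complement of the mirrors in $L$. Its components are convex, and we call them \emph{chambers}. By (C3), $L'$ is the union of the $F_\sigma$ for which $\sigma^P$ is a cell of $X(\cR)$. Map $L'$ to the face poset of $X(\cR)$ by sending $F_\sigma$ to $\sigma^P$. The preimage of the set of faces of $\sigma^P$ is the intersection of $L$ with the star of $F_\sigma$, which is non-empty, open and convex. A map to a poset for which all such preimages are open and contractible is a weak equivalence onto the poset with its order topology, and the latter is weakly equivalent to the order complex \cite[Theorems 6 and 2]{McC}. Hence the components of $X(\cR)$ are contractible and correspond equivariantly to the chambers.

The rest is the classical gallery argument. Fix a chamber $D$, and let $\cR_D$ consist of the $r\in\cR$ whose mirror is a wall of $D$. For such $r$, the chamber $rD$ is adjacent to $D$ across that wall. Any two chambers are joined by a segment crossing finitely many mirrors one at a time, so $\langle\cR_D\rangle$ is transitive on chambers. Every mirror is a wall of some chamber, so $\langle\cR_D\rangle=\langle\cR\rangle$.

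Suppose that $gD=D$, where $g=r_1\cdots r_n$ is a shortest word in $\cR_D$ and $n\geq1$. The closed gallery $D,r_1D,\dots,gD$ crosses some mirror twice, say at steps $i<j$. The reflections $r_1\cdots r_i\cdots r_1$ and $r_1\cdots r_j\cdots r_1$ are then equal. So deleting $r_i$ and $r_j$ gives a shorter word for $g$, a contradiction.
\end{proof}

\subsection{Fixed point complexes of $2$-cuspidal subgroups}\label{cusp}

\subsubsection{Parabolic subgroups of odd index}

\begin{lem}\label{sylow}
Let $Q$ be a finite parabolic subgroup.
\begin{enumerate}
\item The $2$-cuspidal parabolic subgroups of odd index in $Q$ are the parabolic closures of the Sylow $2$-subgroups of $Q$. They form one $Q$-conjugacy class.
\item If $P,Q'\subset Q$ are parabolic and $P$ is $2$-cuspidal, then $\#(Q/Q')^P\equiv[Q:Q']\pmod 2$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $P$ be the closure of a Sylow $2$-subgroup $E$ of $Q$. Then $[Q:P]$ is odd. A parabolic subgroup of odd index in $P$ has a $P$-conjugate containing $E$, so it equals $P$. Conversely, let $P$ be $2$-cuspidal of odd index. A Sylow $2$-subgroup of $P$ is one of $Q$. Its closure has odd index in $P$ and so equals $P$.

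(2) Let $E$ be a Sylow $2$-subgroup of $P$. Its closure is $P$, and the point stabilizers of $Q/Q'$ are parabolic. Hence $P$ has the same fixed points as the $2$-group $E$.
\end{proof}

The next dichotomy is what makes the final answer a sum of homology groups of groups.

\begin{lem}\label{dich}
Let $P\subset Q$ be finite parabolic subgroups with $P$ $2$-cuspidal.
\begin{enumerate}
\item If $[Q:P]$ is odd, then $N_Q(P)=P$.
\item If $[Q:P]$ is even, there is a parabolic subgroup $Q'$ such that $P\subset Q'\subset Q$, $\rk Q'=\rk P+1$ and $[Q':P]$ is even.
\end{enumerate}
\end{lem}

\begin{proof}
We use induction on $\rk Q$. The group $P$ is a product of $2$-cuspidal parabolic subgroups of the irreducible factors of $Q$. So we may assume that $Q$ is irreducible and $P\neq Q$.

\emph{Type $A_{n-1}$.} Here $P=\Sy_{a_1}\times\dots\times\Sy_{a_m}$ with $\sum a_i=n$. By Kummer's theorem on binary carries, $P$ is $2$-cuspidal exactly when all $a_i$ are powers of $2$, and its index is then odd exactly when the $a_i$ are distinct. If they are distinct, $P$ is self-normalizing. If $a_i=a_j=a$ with $i\neq j$, merging these two blocks gives $Q'$, with even index $\binom{2a}{a}$.

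\emph{Types $B_n$ and $D_n$.} Up to a signed permutation of coordinates, $P$ is the product of $\Sy_{a_1}\times\dots\times\Sy_{a_m}$ $(m\geq1)$ with a group of type $B_j$, respectively $D_j$. Here $j+\sum a_i=n$, and $j\neq1$ in type $D$. In type $B$, and in type $D$ with $j\geq2$, absorb the block of size $a_1$ into the last factor. This gives $Q'$, with index $2^{a_1}\binom{j+a_1}{j}$. In type $D$ with $j=0$, replace a factor $\Sy_a$ with $a\geq2$ by the group of type $D_a$, which gives index $2^{a-1}$. If there is no such factor, then $P=1$ and any $Q'$ of rank one will do. Thus $Q'$ always exists. In particular $[Q:P]$ is always even, and $Q$ is $2$-cuspidal by Lemma \ref{sylow}(1).

\emph{Remaining types.} The table lists the exponent of $2$ in the order of $Q$, and in the orders of its standard maximal parabolic subgroups, with one entry for each deleted vertex.
\[
\begin{array}{c|c|l}
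\text{type}&Q&\text{maximal parabolic subgroups}\\\hline
E_6&7&7,7,4,4,4,3\\
E_7&10&9,8,7,5,5,4,4\\
E_8&14&10,10,8,8,7,6,5,5\\
F_4&7&4,4,2,2\\
H_3&3&2,1,1\\
H_4&6&3,3,2,2
\end{array}
\]
Since $D_5$ and $A_1$ are $2$-cuspidal, the only proper inclusions of odd index are $D_5\subset E_6$ and $A_1\subset I_2(m)$ with $m$ odd. In both, $N_Q(P)/P$ has odd order and acts faithfully on the line $V(Q)^P$, so it is trivial. This proves (1).

For (2), the claim is immediate if $\rk Q=\rk P+1$. It follows by induction if $P$ has even index in some proper parabolic subgroup of $Q$. Assume that neither is the case; we derive a contradiction.

If $Q$ has type $E_6$, a Sylow $2$-subgroup of $P$ lies in a parabolic subgroup of type $D_5$. Then so does its closure $P$, with even index, contrary to the assumption.

Otherwise write $Q=W_I$ and $P=W_J$ with $J\subset I$, and let $T=J\cup\{s\}$ for some $s\in I\setminus J$. Then $T\neq I$, so $[W_T:W_J]$ is odd. By (1), $w_T$ does not normalize $W_J$. Hence the subset $J'=w_TJw_T$ of $T$ differs from $J$, and at least three vertices $t\in I$ lie outside $J\cap J'$. For each of them, $W_{I-t}$ contains a $Q$-conjugate of $P$, with odd index by assumption. So three vertices give the same exponent of $2$. This is impossible in rank two, and the table excludes it in types $E_7,E_8,F_4,H_3,H_4$.
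\end{proof}

\subsubsection{Construction of $Y_P$}
Let $P$ be $2$-cuspidal. Let $\mathcal S_P$ be the set of spherical $T$ such that $W_T$ contains a conjugate of $P$ with odd index. By Lemma \ref{sylow}(1), these sets partition the spherical subsets as $P$ runs over the conjugacy classes. Let $\cR_P$ be the set of all elements of $\overline N$ acting as reflections on $(V^*)^P$, and put
\[
Y_P=X(\cR_P)/\overline N .
\]

\begin{prop}\label{YP}
The space $Y_P$ is a finite $K(\pi_P,1)$ complex. It has one cell, of dimension $\#T-\rk P$, for each $T\in\mathcal S_P$.
\end{prop}

\begin{proof}
Let $P\subset W_\sigma$. If the index is odd, the stabilizer of $\sigma^P$ is trivial by Lemma \ref{dich}(1). If it is even, take $Q'\subset W_\sigma$ as in Lemma \ref{dich}(2). The group $N_{Q'}(P)/P=(Q'/P)^P$ has even order by Lemma \ref{sylow}(2). An element of order two in it fixes the hyperplane $(V^*)^{Q'}$ of $(V^*)^P$ pointwise, so it belongs to $\cR_P$. Therefore $X(\cR_P)$ consists of the $\sigma^P$ with $[W_\sigma:P]$ odd, and $\overline N$ permutes these cells freely.

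By Proposition \ref{chamber}, $Y_P$ is a finite-dimensional classifying space of $\overline N/\langle\cR_P\rangle$. This group is thus torsion-free. Since $P$ is finite and $\cR_P$ consists of elements of order two, the group is $\pi_P$.

The types of the cells of $X(\cR_P)$ are exactly the members of $\mathcal S_P$. It remains to see that two cells $\sigma^P$ and $(g\sigma)^P$ of the same type lie in one orbit. Both $P$ and $g^{-1}Pg$ are $2$-cuspidal of odd index in $W_\sigma$. By Lemma \ref{sylow}(1), $g^{-1}Pg=hPh^{-1}$ for some $h\in W_\sigma$. Then $gh$ normalizes $P$ and sends $\sigma$ to $g\sigma$.
\end{proof}

\begin{prop}\label{split2}
There is an isomorphism of chain complexes
\[
\Sal_*\otimes_W\Z_2\cong\bigoplus_PC_{*-\rk P}(Y_P;\Z_2).
\]
\end{prop}

\begin{proof}
Modulo $2$, the coefficient of $e_{T-s}$ in $\partial e_T$ is $[W_T:W_{T-s}]$. When this index is odd, $T$ and $T-s$ lie in the same $\mathcal S_P$. So the left side is the direct sum of the subcomplexes spanned by the sets $\mathcal S_P$.

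Let $T,T-s\in\mathcal S_P$, and lift the cell $T$ of $Y_P$ to $\sigma^P$. The mod $2$ incidence number of $T$ and $T-s$ in $Y_P$ counts the $P$-stable facets of $\sigma$ of type $T-s$. If $\tau$ is any facet of that type, the count is $\#(W_\sigma/W_\tau)^P$. By Lemma \ref{sylow}(2), it is congruent to $[W_T:W_{T-s}]$.
\end{proof}

\subsection{Fixed point complexes of involutions}\label{inv}

\subsubsection{Construction of $\eps_w$}
Let $w$ be an involution and $P_w$ its parabolic closure. By Theorem \ref{Ric}, we have $V(P_w)=V_w$ and $\Phi(P_w)=\{\alpha\mid w\alpha=-\alpha\}$. As $w$ is the only element of $P_w$ acting as $-1$ on $V_w$, we also have $N_W(P_w)=C_W(w)$.

Let $\Delta_w$ be the product of the positive roots in $\Phi(P_w)$, taken in the symmetric algebra of $V$. For $g\in W$,
\[
g\Delta_w=\delta(g,w)\,\Delta_{gwg^{-1}},\qquad
\delta(g,w)=(-1)^{\#\{\alpha\in\Phi(P_w)\mid\alpha>0,\ g\alpha<0\}}.
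\]
Define a character of $C_W(w)$ by
\[
\eps_w(g)=\delta(g,w)\det(g|_{V_w}).
\]
A reflection $s_\alpha$ commutes with $w$ exactly when $w\alpha=\pm\alpha$. Both factors of $\eps_w(s_\alpha)$ are $1$ if $w\alpha=\alpha$, and both are $-1$ if $w\alpha=-\alpha$. Hence $\eps_w$ descends to $G_w$. Concretely, every element of $G_w$ has a representative permuting a fixed simple system of $P_w$, and $\eps_w$ is the sign of that permutation.

\subsubsection{Construction of $Z_w$}
Call a pair $(w,\sigma)$ \emph{admissible} if $w$ is an involution in $W_\sigma$ that fixes no root in $\Phi(W_\sigma)$.

\begin{lem}\label{adm}
\begin{enumerate}
\item The pairs $(w_T,\sigma_T)$, with $T$ spherical, form a set of representatives for the $W$-orbits of admissible pairs.
\item If $(w,\sigma)$ is admissible and $g\in C_{W_\sigma}(w)$, then $\delta(g,w)=(-1)^{\ell(g)}$.
\item If $(w,\sigma)$ is admissible, no prime factor of the order of $C_{W_\sigma}(w)/P_w$ exceeds $d(\G)$. If moreover $\rk w\leq1$, this group is trivial and $\dim\sigma\leq2\rk w$.
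\end{enumerate}
\end{lem}

\begin{proof}
(1) The element $w_T$ changes the sign of every root of $W_T$, so $(w_T,\sigma_T)$ is admissible. Different $T$ give different orbits. Conversely, let $(w,\sigma_T)$ be admissible. No root of $W_T$ is orthogonal to $V_w$, so $V_w$ contains a regular vector $x$ of $V(W_T)$. After conjugating in $W_T$, we may assume that $x$ lies in the fundamental chamber. Then $wx=-x$ forces $w=w_T$.

(2) By (1), we may take $(w,\sigma)=(w_T,\sigma_T)$. The involution $\alpha\mapsto-w\alpha$ of $\Phi(W_T)$ preserves positivity and commutes with $g$. Hence it acts on the set of the $\ell(g)$ positive roots made negative by $g$. Its fixed points in this set are the roots counted by $\delta(g,w)$.

(3) The group $C_{W_T}(w_T)/P_{w_T}$ is a product over the components of $T$, and $\rk w_T$ is additive. A component on which $w_T=-1$ contributes the trivial group, and contributes its full rank to $\rk w_T$. The other components are listed below, with $j=\lfloor(n+1)/2\rfloor$.
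\[
\begin{array}{c|c|c|c|c}
T&C_{W_T}(w_T)&P_{w_T}&\text{index}&\rk w_T\\\hline
A_n&\Z_2\wr\Sy_j&\Z_2^j&j!&j\\
D_n\ (n\geq5\text{ odd})&W(B_{n-1})&W(D_{n-1})&2&n-1\\
E_6&W(F_4)&W(D_4)&6&4\\
I_2(m)\ (m\text{ odd})&\Z_2&\Z_2&1&1
\end{array}
\]
The graphs $A_n$, $D_n$ and $E_6$ contain $A_{2j-1}$, $A_3$ and $A_5$ respectively. Both claims follow.
\end{proof}

Let $\cR_w\subset C_W(w)/P_w$ be the set of images of the $s_\alpha$ with $w\alpha=\alpha$. These act as reflections on $(V^*)^{P_w}$, because this space is the annihilator of $V_w$ and $\alpha\notin V_w$. The cells of $X(\cR_w)$ are the $\sigma^w=\sigma^{P_w}$ with $(w,\sigma)$ admissible. The quotient of $C_W(w)/P_w$ by $\langle\cR_w\rangle$ is $G_w$.

Choose a component $Z_w$ of $X(\cR_w)$. By Proposition \ref{chamber}, it is contractible and its stabilizer is identified with $G_w$. The stabilizer in $G_w$ of a cell $\sigma^w$ of $Z_w$ is $C_{W_\sigma}(w)/P_w$. For a vertex we have $W_\sigma=P_w$, so vertex stabilizers are trivial.

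\begin{prop}\label{splitZ}
There is an isomorphism of chain complexes
\[
\Sal_*\otimes_W\Z\cong\bigoplus_wC_{*-\rk w}(Z_w)\otimes_{G_w}\Z^{\eps_w},
\]
where $w$ runs over the conjugacy classes of involutions. Each orbit of cells contributes one copy of $\Z$ to the right side.
\end{prop}

\begin{proof}
Let $K_*$ be generated by symbols $\langle w,\sigma\rangle$ of degree $\dim\sigma$, where $(w,\sigma)$ is admissible and $\sigma$ is oriented. The only relations are that reversing the orientation changes the sign. Put
\[
\partial\langle w,\sigma\rangle=\sum_\tau[\sigma:\tau]\langle w,\tau\rangle,\qquad
g\langle w,\sigma\rangle=\delta(g,w)\langle gwg^{-1},g\sigma\rangle ,
\]
where $\tau$ runs over the $w$-stable facets of $\sigma$ and $[\sigma:\tau]$ is the incidence number in $X$. The formula for $g\Delta_w$ shows that this defines an action of $W$, and the action commutes with $\partial$. We compute the coinvariants $(K_*)_W$ in two ways.

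First fix $w$ and orient $V_w$. The decomposition $V(W_\sigma)=V(W_\sigma)^w\oplus V_w$ matches orientations of $\sigma$ with orientations of $\sigma^w$. The outward normal of a $w$-stable facet $\tau$ is fixed by $w$, and it is the outward normal of $\tau^w$ in $\sigma^w$. Hence $[\sigma:\tau]=[\sigma^w:\tau^w]$. In particular $\partial^2=0$. An element $g\in C_W(w)$ changes the orientation of $V_w$ by $\det(g|_{V_w})$. So the symbols with first entry $w$ span the $C_W(w)$-complex $C_{*-\rk w}(X(\cR_w))\otimes\Z^{\eps_w}$. Since $C_W(w)$ is transitive on the components of $X(\cR_w)$, the complex $(K_*)_W$ is the right side of the proposition.

Next, an element $g\in W_\sigma$ changes the orientation of $\sigma$ by $(-1)^{\ell(g)}$. By Lemma \ref{adm}(2), the stabilizer of an admissible pair therefore fixes its symbol. By Lemma \ref{adm}(1), $(K_*)_W$ is free abelian on the classes $x_T$ of the symbols $\langle w_T,\sigma_T\rangle$. By \eqref{bd},
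\[
\partial\langle w_T,\sigma_T\rangle=\sum_{s\in T}[T:s]\sum_\beta(-1)^{\ell(\beta)}\langle w_T,\beta\sigma_{T-s}\rangle,
\]
where $\beta$ runs over the $f(T,s)$ elements of $D(T,s)$ whose coset is fixed by $w_T$.

Left multiplication by $w_T$ reverses the order of lengths in $W_T$. It thus sends such a $\beta$ to the longest element of its coset, that is, $w_T\beta=\beta w_{T-s}$. Taking lengths gives $\ell(w_T)=\ell(w_{T-s})+2\ell(\beta)$. With $\eta_T=(-1)^{\lfloor\ell(w_T)/2\rfloor}$, it follows that $(-1)^{\ell(\beta)}=\eta_T\eta_{T-s}$. Furthermore, $\beta$ keeps the positive roots of $W_{T-s}$ positive. So $\delta(\beta,w_{T-s})=1$ and $\langle w_T,\beta\sigma_{T-s}\rangle=\beta\langle w_{T-s},\sigma_{T-s}\rangle$. We conclude that
\[
\partial(\eta_Tx_T)=\sum_{s\in T}[T:s]\,f(T,s)\,\eta_{T-s}x_{T-s}.
\]
By \eqref{triv}, the map $e_T\mapsto\eta_Tx_T$ is an isomorphism $\Sal_*\otimes_W\Z\to(K_*)_W$.
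\end{proof}

\begin{prop}\label{free}
There are a non-negative complex $B_*$ of free $\Z G_w$-modules and a $G_w$-chain map $B_*\to C_*(Z_w)$ that becomes an isomorphism after applying $-\otimes_{G_w}\Z^{\eps_w}$.
\end{prop}

\begin{proof}
For a cell $\sigma^w$ of $Z_w$, consider the positive systems $\Psi\subset\Phi(W_\sigma)$ with $w\Psi=-\Psi$. They exist by Lemma \ref{adm}(1). Since $W_\sigma$ is simply transitive on all positive systems, $C_{W_\sigma}(w)$ is simply transitive on these. Hence the stabilizer of $\sigma^w$ in $G_w$ is simply transitive on the set $\Omega(\sigma)$ of their $P_w$-orbits. For a face $\tau^w$ of $\sigma^w$, intersection with $\Phi(W_\tau)$ gives a map $\Omega(\sigma)\to\Omega(\tau)$, written $\omega\mapsto\omega|_\tau$. These maps are equivariant and compatible with composition.

Let $B_*$ be generated by the pairs $(\sigma^w,\omega)$ with $\sigma^w$ oriented and $\omega\in\Omega(\sigma)$, subject to the usual sign rule for orientations. Put
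\[
\partial(\sigma^w,\omega)=\sum_{\tau}[\sigma^w:\tau^w]\,(\tau^w,\omega|_\tau).
\]
Compatibility of the restrictions gives $\partial^2=0$. As a $\Z G_w$-module, $B_*$ is free with one generator for each orbit of cells. Forgetting $\omega$ is a chain map to $C_*(Z_w)$. It has the required property by the last sentence of Proposition \ref{splitZ}.
\end{proof}

\subsection{Proof of main results}\label{proof}
Let a group $G$ act on a contractible complex $Z$ by permuting its cells, and let $M$ be a $G$-module. A free resolution $F_*$ of $\Z$ admits an augmentation-preserving chain map to $C_*(Z)$, unique up to homotopy. It induces
\[
\theta:H_*(G;M)\to H_*(C_*(Z)\otimes_GM).
\]

\begin{lem}\label{edge}
\begin{enumerate}
\item Let $B_*$ be a non-negative complex of free $\Z G$-modules and $\rho:B_*\to C_*(Z)$ a $G$-chain map such that $\rho\otimes_GM$ is an isomorphism. Augment $B_*$ through $\rho$. Then the canonical map $H_*(B_*\otimes_GM)\to H_*(G;M)$ is injective, and $\theta$ is a split epimorphism.
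\item If the vertex stabilizers are trivial, $\theta$ is bijective in degrees $0$ and $1$.
\item If all cell stabilizers have finite orders invertible in a subring $\Lambda\subset\mathbb Q$, then $\theta\otimes\Lambda$ is bijective.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The canonical map is induced by an augmentation-preserving chain map $B_*\to F_*$. Since $B_*$ is free and $C_*(Z)$ is a resolution, the composite $B_*\to F_*\to C_*(Z)$ is homotopic to $\rho$ \cite[Lemma I.7.4]{Brown}. So the canonical map followed by $\theta$ is an isomorphism.

(2) Take $F_0=C_0(Z)$, and let $I$ be the kernel of its augmentation. By right exactness, both groups in degree $0$ are $\Z\otimes_GM$, and both groups in degree $1$ are the kernel of $I\otimes_GM\to F_0\otimes_GM$.

(3) In this case $C_*(Z)\otimes\Lambda$ is a projective resolution of $\Lambda$ over $\Lambda G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
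Part (1) follows from Theorem \ref{Sal} and Propositions \ref{YP} and \ref{split2}.

For (2), define $\rho:\Sal_*\to C_*(X)$ by $e_T\mapsto\sigma_T$. This is a chain map by \eqref{bd}, and $\rho\otimes_W\Z_2$ maps a basis bijectively to a basis. Apply Lemma \ref{edge}(1). The canonical map is induced by the classifying map of the $W$-covering $M(\G)\to N(\G)$, so it is $p_*c_*$.

For (3), take the sum of the maps $\theta$ for the triples $(G_w,Z_w,\Z^{\eps_w})$. By Proposition \ref{splitZ}, its target is $H_k(N(\G);\Z)$. It is a split epimorphism by Proposition \ref{free} and Lemma \ref{edge}(1). It is bijective after inverting $d(\G)!$ by Lemmas \ref{adm}(3) and \ref{edge}(3). The same two lemmas, with $\Lambda=\Z$, show that $\theta$ is bijective in all degrees when $\rk w\leq1$. If $\rk w\geq2$ and $k\leq3$, then $k-\rk w\leq1$ and Lemma \ref{edge}(2) applies.
\end{proof}

Theorems \ref{A} and \ref{B} now follow from Theorem \ref{Kpi1}.

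\begin{rem}
Theorem \ref{main}(2) shows, independently of \cite{OpenAI}, that $c_*$ is injective on mod $2$ homology. So the sum in Theorem \ref{A} embeds in $H_k(A(\G);\Z_2)$ without any appeal to asphericity. Akita and Liu \cite{AL} obtained this injectivity in degree $2$.
\end{rem}

We next spell out the low degrees. Let $n(\G)$ be the number of conjugacy classes of parabolic subgroups of types $A_3$, $B_3$, $H_3$ and $A_1\times I_2(m)$ with $m\geq2$ even. These are the $2$-cuspidal types of rank three. Since each $Y_P$ is connected, $n(\G)$ can be read off from $\G$. It counts the subsets of $S$ of these types, up to the equivalence relation generated by identifying two subsets whose groups have odd index in a common finite $W_T$ of rank four.

\begin{cor}\label{low}
For every Coxeter graph $\G$,
\begin{align*}
H_2(A(\G);\Z_2)&\cong\Z_2^{p(\G)+q(\G)},\\
H_3(A(\G);\Z_2)&\cong\Z_2^{n(\G)}\oplus H_1(\G_{sq};\Z_2),\\
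H_3(A(\G);\Z)&\cong\Z^a\oplus\Z_2^b\oplus\bigoplus_{\rk w=2}H_1(G_w;\Z^{\eps_w}).
\end{align*}
Here $a$ and $b$ count the conjugacy classes of involutions of rank $3$ with $\eps_w$ trivial and non-trivial, respectively.
\end{cor}

\begin{proof}
The inclusions of odd index were determined in the proof of Lemma \ref{dich}. They give the following description of $Y_P$ for $\rk P\leq2$. It is a point for $P=1$. The $Y_P$ of type $A_1$ are the components of $\G_{odd}$, and those of type $A_1\times A_1$ are the components of $\G_{sq}$. Each edge with even label $m\geq4$ gives its own class of type $I_2(m)$, for which $Y_P$ is a point. The first two formulas now follow from Theorem \ref{A} and \eqref{pq}.

For the third, use Theorem \ref{B}. If $\rk w\leq1$, then $G_w$ acts freely on $Z_w$ and $\dim Z_w\leq1$ by Lemma \ref{adm}(3), so $w$ contributes nothing in degree $3$. If $\rk w=3$, the contribution is $H_0(G_w;\Z^{\eps_w})$, which is $\Z$ or $\Z_2$ as stated.
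\end{proof}

\begin{cor}\label{finite}
If $W$ is finite, then $\dim H_k(A(\G);\Z_2)$ is the number of conjugacy classes of $2$-cuspidal parabolic subgroups of rank $k$.
\end{cor}

\begin{proof}
All the groups $\pi_P$ are trivial.
\end{proof}

\begin{ex}
In type $E_6$ the $2$-cuspidal classes are $1$, $A_1$, $A_1^2$, $A_1^3$, $A_3$, $A_3\times A_1$, $D_4$ and $D_5$. The mod $2$ Poincar\'e polynomial is thus $1+t+t^2+2t^3+2t^4+t^5$, in agreement with Salvetti's computation \cite{Sal}.
\end{ex}

\begin{ex}\label{sharp}
In type $A_3$, let $w=(12)(34)$. Then $G_w$ has order two and $\eps_w$ is non-trivial, so $H_2(G_w;\Z^{\eps_w})\cong\Z_2$. But $H_4(A(\G);\Z)=0$ for dimension reasons. Hence the range $k\leq3$ in Theorem \ref{B} cannot be enlarged.
\end{ex}

\subsection{Affine type $\widetilde A$}
We close with the one classical family that is not treated in \cite{Wei}. Its rational cohomology is studied in \cite{CMS}. For a partition $\lambda$, let $m(\lambda)$ be the number of parts and $r(\lambda)$ the number of distinct parts.

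\begin{thm}
For $n\geq2$,
\[
\sum_k\dim H_k(A(\widetilde A_{n-1});\Z_2)\,t^k=\sum_\lambda\min(\lambda)\,t^{\,n-m(\lambda)}(1+t)^{r(\lambda)-1},
\]
where $\lambda$ runs over the partitions of $n$ into powers of $2$.
\end{thm}

\begin{proof}
Here $W=L_0\rtimes\Sy_n$ with $L_0=\{x\in\Z^n\mid\sum x_i=0\}$, acting on $\mathbb R^n/\mathbb R(1,\dots,1)$. Finite parabolic subgroups correspond to their fixed flats. A flat is a $\Z^n$-translate of the space of vectors constant on the blocks of a set partition, say with block sizes $\lambda$. The corresponding subgroup $P$ has rank $n-m(\lambda)$, and it is $2$-cuspidal exactly when all parts are powers of $2$.

The $W$-orbits of flats of type $\lambda$ are classified by the coordinate sum of the translation vector modulo $\gcd(\lambda)$. In the $2$-cuspidal case there are therefore $\min(\lambda)$ classes. Their normalizers are isomorphic, since $\Z^n$ normalizes $W$. For the flat through the origin,
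\[
N_W(P)/P=\Big\{x\in\Z^{m(\lambda)}\ \Big|\ \sum\lambda_ix_i=0\Big\}\rtimes H,
\]
where $H$ is the group of permutations of equal parts.

Summing the coordinates over equal parts maps this group onto a free abelian group of rank $r(\lambda)-1$. The kernel is generated by the elements $(ij)$ and $(u_i-u_j)\cdot(ij)$, where $\lambda_i=\lambda_j$ and the $u_i$ are the standard basis vectors. All of these have order two. Hence $\pi_P\cong\Z^{r(\lambda)-1}$, and Theorem \ref{A} gives the formula.
\end{proof}

\end{document}
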